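# Torsion packets on semistable curves over ramified p-adic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let X be a curve of genus at least two with semistable Jacobian over a p-adic field of absolute ramification index e. We prove that if p ≥ 7e, every Galois-stable torsion packet on X is unramified, apart from hyperelliptic branch points. There is no hypothesis on the p-rank, and the bound does not depend on the genus. We give counterexamples with p = 4e+1. In particular, the semistable analogue of Coleman's conjecture holds for p ≥ 7 and fails for p = 5.

## 1. Introduction

Let K be a complete discretely valued field of characteristic 0, with perfect residue field k of characteristic p. Write O for its ring of integers, π for a uniformizer and v for the valuation with v(π) = 1. Put

$$e=v(p),\qquad \varepsilon=e/(p-1).$$

Let X/K be a smooth projective geometrically connected curve of genus g ≥ 2, with Jacobian J. We study points $P\in X(\bar K)$ satisfying:

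**(T)** the class $[\sigma P-P]\in J(\bar K)$ is torsion for every σ in the inertia group.

Every point of a Galois-stable torsion packet satisfies (T). So does every point mapping into the division hull of J(K) under a K-rational Albanese embedding. Coleman [Co] conjectured that Galois-stable torsion packets are unramified when e = 1, p ≥ 5 and X has good reduction.

### Previous results

* **Good reduction, e = 1.** Coleman proved his conjecture when p > 2g, and when the reduction is ordinary or superspecial. Hoshi [H1, H2] obtained further cases. Minamide [Mi] recently proved it in full: if e = 1, p ≥ 5 and J has good reduction, then (T) implies that P is unramified.
* **Semistable reduction, e = 1.** Tamagawa [Ta] treated *ordinary* semistable Jacobians, for torsion points relative to a rational base point. Such a point, if not a hyperelliptic branch point, is unramified when p ≥ 5 and g ≥ 5, when p ≥ 7 and g ≥ 4, and when p ≥ 29 and g ≥ 3; see [BR, §4]. Hoshi [H1] has partial results without ordinarity.
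* **Semistable reduction, arbitrary e.** For odd p, Rössler [Rö] showed that torsion points on X are defined over a quadratic extension of $K^{\rm nr}(J[p])$.

### New results

We remove the hypotheses of good reduction, ordinarity and e = 1 simultaneously.

**Theorem 1.** *Suppose that J has semistable reduction and that P satisfies (T).*

*(a) If p > 6e+1, or if (p,e) = (7,1), then either P is unramified, or P is a hyperelliptic branch point with ramification index 2.*

*(b) If J has good reduction and p > 6e−3, then P is unramified.*

The exception in (a) occurs on semistable curves of the form $y^2=(x^2-\pi)f(x)$. The case e = 1 of (b) is Minamide's theorem, which we do not use.

**Theorem 2.** *For every prime p ≡ 1 (mod 4), there are a field K with e = (p−1)/4 and a semistable curve of genus 2 over K having a ramified point that satisfies (T) and is not a hyperelliptic branch point.*

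Thus the bound p ≥ 7 is optimal for e = 1, and the bound in (a) must grow linearly with e. For e ≥ 2 we do not decide whether (a) holds in the range 4e+1 < p ≤ 6e+1.

**Corollary.** *Let X be a curve of genus at least two over a number field F. Let T be a Galois-stable torsion packet with its hyperelliptic branch points removed. Then F(T)/F is unramified at every prime $\mathfrak p\mid p$ of semistable reduction with $p\ge 7e(\mathfrak p/p)$.*

### Method

We start from the idea of Iovita, Morrow and Zaharescu [IMZ]: the ramification of a torsion point of a formal group is detected by the Kähler differentials of its coordinates, and these can be studied through the power series [p].

A quantitative form of this idea (Proposition 2.4) shows that the p-primary parts of the classes [σP−P] are killed by p. We then replace the first differential by a Taylor expansion of order p−1 with respect to π. To define it, we pass to characteristic p through the ring W[[u]] used by Breuil and Kisin.

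A ramified point then produces an arc in the special fibre along which the abelian integrals are, to high order, polynomials of degree at most e. The equations of the special fibre force this arc to come from a rational curve, which is impossible.

**Conventions.** Replacing K by the completion of $K^{\rm nr}$, we assume that k is algebraically closed, and we put W = W(k). "Unramified" now means "K-rational". In §§2–5 we assume p > 6e−3. Then p ≥ 5 and p−1 > 3e, so ε < 1/3.

## 2. Differentiating division points

Let $\mathcal F$ be a commutative formal Lie group over O. For a point a of $\mathcal F$, let v(a) be the least valuation of its coordinates.

Since [p] multiplies invariant forms by p, its coordinates have the form
$$pt_l+p\cdot(\text{terms of degree}\ge2)+(\text{a series in the }t_i^p\text{ without constant term}).$$
Consequently
$$v([p]a)\ge\min\{e+v(a),\,p\,v(a)\},\qquad v(a)\le\varepsilon\ \text{ if } a\ne0\text{ is torsion}. \tag{2.1}$$

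A bar denotes reduction modulo π. For $t=(t_1,\dots,t_\nu)$ we write $t^p=(t_1^p,\dots,t_\nu^p)$.

**Lemma 2.1.** *Let $B:\operatorname{Spf}O[[t]]\to\mathcal F$ satisfy B(0) = 0. Let $a\in\mathfrak m_{\bar K}^\nu$ be such that [p]B(a) is K-rational. Let φ be a function on $\mathcal F$ with φ(0) = 0, and let ω be the invariant form equal to dφ at 0. Then*
$$H(t)=\varphi\big([p]B(t)-[p]B(a)\big)\in O[[t]]$$
*vanishes at a, and*
$$H=pF(t)+G(t^p),$$
*where F and G have coefficients in O and no monomial of F is a p-th power. Moreover:*

1. *In degrees less than p, $\bar F$ agrees with the primitive of $B^*\omega$.*
2. *Suppose $\bar\varphi$ factors through a homomorphism $\mathcal F_k\to\mathcal G$ of formal Lie groups whose composite with $\bar B$ does not involve $t_l$. Then neither $\bar F$ nor $\bar G$ involves $t_l$.*

*Proof.* Put $\Delta=[p]B(t)-[p]B(a)$, and write $d\varphi=\sum c_j\omega_j$ in a basis of invariant forms. Then dH = pη, where
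$$\eta=\sum c_j(\Delta)\,B^*\omega_j.$$
This gives the decomposition of H. If $p\nmid n_l$, the coefficient of $t^n$ in F is $n_l^{-1}$ times the coefficient of $t^n\,dt_l/t_l$ in η.

Since $\Delta\equiv0$ modulo $(\pi,t^p)$, we have $\eta\equiv B^*\omega$ modulo this ideal. This proves (1). In (2), both $\bar H$ and $\bar\eta$ can be computed in $\mathcal G$, so they involve neither $t_l$ nor $dt_l$. ∎

### Passage to characteristic p

Put $\mathfrak S=W[[u]]$. The kernel of the map $\mathfrak S\to O$, u ↦ π, has a generator E with
$$E(0)=p,\qquad E\equiv c_Eu^e \pmod p,\qquad c_E\in k^\times.$$

A *lift* of $a\in\mathfrak m_{\bar K}^\nu$ consists of a finite free local $\mathfrak S$-algebra R, elements $T_1,\dots,T_\nu\in R$, and an embedding of O-algebras $R/E\hookrightarrow\bar K$ sending T to a. We write $R^\flat=R/p$.

**Lemma 2.2.** *Let $H=pF+G(t^p)$ vanish at a, and let (R,T) be a lift of a. Let $\mathfrak b\subset R$ be an ideal such that $R/\mathfrak b$ has no p-torsion. Assume that $\mathfrak b$ contains u, and contains $T_l^p$ for each variable $t_l$ occurring in $\bar G$. Then there is $\Psi\in R^\flat$ with*
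$$\Psi\equiv\bar F(T)\pmod{\mathfrak b},\qquad \Psi=\sum_{i=0}^e u^{-i}b_i^{\,p},$$
*where each $b_i$ is a power series in T over k.*

*Proof.* Lift F and G coefficientwise to $\tilde F,\tilde G$ over $\mathfrak S$, lifting multiples of π to multiples of u. Since H(a) = 0, we have π | G(0). Hence $\tilde G(T^p)\in\mathfrak b$.

By the definition of a lift,
$$p\tilde F(T)+\tilde G(T^p)=E\Phi\qquad\text{for some }\Phi\in R.$$
Modulo $\mathfrak b$ this reads $p\tilde F(T)\equiv p\Phi$. Thus $\Phi\equiv\tilde F(T)$ modulo $\mathfrak b$.

Modulo p the same equation gives
$$\Phi=c_E^{-1}u^{-e}\tilde G(T^p)=\sum_{i\le e}u^{-i}b_i^{\,p},$$
because k is perfect. Discard the terms with i < 0, whose sum lies in $uR^\flat$. ∎

We use two constructions of lifts.

**Monomial lifts.** Suppose the coordinates of a lie in K(s), where $s^m=\pi$ and p ∤ m. Regard s also as a variable with $u=s^m$, and choose series $T_l\in sW[[s]]$ representing the $a_l$. Let Σ ⊂ ℕ be a monoid containing m and all exponents occurring in the $T_l$.

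Then $R=W[[s^n:n\in\Sigma]]$ is a lift. Indeed, it has an $\mathfrak S$-basis of monomials whose exponents are distinct modulo m. Its quotients by monomial ideals have no p-torsion.

**Lifts of minimal polynomials.** Let $a\in\mathfrak m_{\bar K}\setminus K$ have valuation τ and minimal polynomial f of degree m. There is a monic lift $\tilde f=\sum\tilde f_lx^l\in\mathfrak S[x]$ of f such that
$$u^{\lceil(m-l)\tau\rceil}\mid\tilde f_l,\qquad \tilde f_0\in u^{m\tau}\mathfrak S^\times,\qquad \tilde f\bmod p\ \text{ is separable}. \tag{2.2}$$

The first two conditions come from the Newton polygon of f. For the third, add $Eu^lx$ with l large. This works because, modulo p, the rational function $\tilde f(x)/x$ has a simple pole, so it has only finitely many critical values. All roots of $\tilde f$ mod p have u-adic valuation τ.

### Taylor expansion

Let $\mathbb F$ be a finite separable extension of k((u)), with v(u) = 1. Each $f\in\mathbb F$ can be written uniquely as
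$$f=\sum_{i=0}^{p-1}f_i,\qquad f_i\in u^{-i}\mathbb F^p.$$
Call $f_i$ the component of *weight* i. The element u has weight p−1. The elements Ψ of Lemma 2.2 have only weights ≤ e.

The map
$$\psi:\mathbb F\to\mathbb F[\mu]/(\mu^p),\qquad \psi(f)=\sum_i f_i(1+\mu)^i$$
is a continuous ring homomorphism. It is Taylor expansion under u ↦ u/(1+μ). If $\psi(f)=\sum_{n<p} c_n\mu^n$ and γ ∈ ℝ, put
$$w_\gamma(f)=\min_n\,\{v(c_n)+n\gamma\}.$$
This is continuous and nondecreasing in γ, and equals v(f) for large γ. It satisfies $w_\gamma(ff')\ge w_\gamma(f)+w_\gamma(f')$. For γ ≤ 0,
$$w_\gamma(f)=\min_i\{v(f_i)+i\gamma\}.$$

For rational γ, let $O_\gamma$ be the ring $\{f:w_\gamma(f)\ge0\}$. Choose $\varpi\in\bar{\mathbb F}$ of valuation γ. Substituting μ = ϖz and reducing the coefficients gives a k-algebra homomorphism
$$j:O_\gamma\to k[z]/(z^p),$$
with kernel $\{w_\gamma>0\}$. The following properties are immediate.

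* If f has only weights ≤ e, then j(f) is a polynomial of degree ≤ e.
* If γ < 0, then j sends a component of weight i into $kz^i$.
* If $f\in O_\gamma$ and v(f) > 0, then j(f) ∈ (z) and $w_\gamma(f^p)>0$. Hence power series over k in finitely many such elements lie in $O_\gamma$, and j commutes with them.

**Lemma 2.3.** *Let $\Psi=\sum_{i=0}^eu^{-i}b_i^p\in\mathbb F$ have valuation τ > 0. Assume that each $v(b_i)$ is either 0 or at least τ. Then*
$$w_{-1/(p-1)}(\Psi)\le0.$$
*If $\mathbb F=k((s))$ with $u=s^m$, the weight i of the leading monomial of Ψ satisfies (p−1)τ ≤ i ≤ e.*

*Proof.* Choose i with $p\,v(b_i)-i\le\tau$. If $v(b_i)=0$, this component has valuation −i ≤ i/(p−1). Otherwise pτ−i ≤ τ, so the component has valuation at most τ ≤ i/(p−1). This proves the first assertion.

In k((s)), different components involve different monomials, so all components have valuation at least τ. The second alternative therefore applies to the component containing the leading monomial. ∎

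### The first differential

**Proposition 2.4.** *Let M be a finite Galois-stable group of points of $\mathcal F$ with pM ≠ 0. Then K(M) ≠ K(M[p]).*

*Proof.* Put L = K(M[p]). The closure of M[p] in $\mathcal F$ is a finite flat commutative group scheme killed by p. Fontaine's theorem [Fo, Théorème A and its corollary] bounds the different of the field of points of such a scheme:
$$v(\mathcal D_{L/K})<e+\varepsilon. \tag{2.3}$$

Choose a nonzero point a in a simple Galois submodule of pM. This submodule is killed by p, and wild inertia acts trivially on it. Thus a is defined over a subfield K(s) ⊂ L with $s^m=\pi$ and p ∤ m. Let $a_l$ be a coordinate of least valuation ρ = n/m. By (2.1), ρ ≤ ε.

Apply Lemma 2.1 with B the identity and $\varphi=t_l$. Then apply Lemma 2.2 to the monomial lift given by Teichmüller expansions, with $\mathfrak b$ generated by the monomials of valuation greater than ρ. The resulting Ψ has valuation ρ. By Lemma 2.3, $s^n$ has nonzero weight, that is, p ∤ n.

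It follows that $da_l$ is a unit multiple of $s^{n-1}ds$ in
$$\Omega_{O[s]/O}=\big(O[s]/s^{m-1}\big)\,ds.$$
Its annihilator has valuation 1−ρ. The same holds in $\Omega_{O_L/O}\cong O_L/\mathcal D_{L/K}$, because $O_L\otimes\Omega_{O[s]/O}\to\Omega_{O_L/O}$ is injective by transitivity of the different.

Suppose M is defined over L. Then a = [p]a′ with a′ defined over L, so $da_l\in p\,\Omega_{O_L/O}$. Hence
$$v(\mathcal D_{L/K})\ge e+1-\rho>e+\varepsilon,$$
contradicting (2.3). ∎

## 3. Polynomial arcs

Let C be a smooth projective curve over k, and let q ∈ C have local parameter x. Let V be a space of meromorphic forms with at most simple poles at q.

A *polynomial arc* for V, of order i and precision n, is a substitution
$$x=x(z)\in z^ik[[z]]^\times,\qquad 1\le i\le e,$$
under which every ω ∈ V becomes $\hat\theta\,dz/z$, with $\hat\theta$ congruent modulo $z^n$ to a polynomial θ of degree ≤ e.

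We consider three types of spaces V.

* **Type I.** g(C) ≥ 2 and $V=H^0(C,\Omega^1)$.
* **Type II.** g(C) ≤ 1, and V has a basis $\omega_0,\omega_1$ of forms regular at q. The form $\omega_0$ has no zeros, and the polar divisor of $\omega_1$ has degree 2.
* **Type III.** As in type II, except that $\omega_1$ has a simple pole at q. If g(C) = 0, we also require that the two forms together have at least three distinct poles.

**Proposition 3.1.** *Assume n > 3e. There is no polynomial arc for type I or II if n+4i > 6e, and none for type III if n+i > 6e. If there is one for type III with (p,e,n) = (7,1,5), then C is a supersingular elliptic curve.*

*Proof.* Suppose that an arc exists. If ω has order l at q, then $\hat\theta$ has order (l+1)i.

In types I and II, V contains a form of order 0 at q and a form of order 1 or 2. In type III it contains forms of orders 0 and −1. Since n > 3e, the corresponding polynomials θ are nonzero and not proportional.

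*Type I, C not hyperelliptic.* The canonical curve is cut out by quartics: it is a plane quartic, or its ideal is generated by quadrics and cubics [SD]. Evaluate such a quartic on the polynomials θ. The result has degree ≤ 4e and vanishes to order at least n+3i > 4e, so it is zero. We obtain a nonconstant map $\mathbb P^1\to C$, which is impossible.

*A common relation in the remaining cases.* We claim that there are forms $\omega_0,\omega_1\in V$, with $\omega_0$ of order 0 at q, such that the functions
$$h=\omega_1/\omega_0,\qquad w=dh/\omega_0$$
satisfy 1 ≤ deg h ≤ 2, k(C) = k(h,w) and $w^2=f(h)$ for a polynomial f.

If C is hyperelliptic, choose an equation $w^2=f(h)$ with h(q) finite, and put $\omega_l=h^l\,dh/w$ for 0 ≤ l < g(C). Here deg f ≤ 2g(C)+2 ≤ 6(g(C)−1).

In types II and III take the given basis. Then deg h ≤ 2, because $\omega_0$ has no zeros. If deg h = 2, the trace of $\omega_0$ to the h-line has at most one simple pole, so it vanishes. In that case w is anti-invariant under the involution. For either degree, $w^2\in k(h)$ and k(C) = k(h,w). The polar divisor of w is at most twice that of h, so f is a polynomial of degree ≤ 4. This proves the claim.

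Put D = z d/dz and $[\theta,\theta']=\theta D\theta'-\theta'D\theta$. Along the arc,
$$[\hat\theta_0,\hat\theta_1]^2=\hat\theta_0^{\,6}\,f(\hat\theta_1/\hat\theta_0). \tag{3.1}$$
The right side is a sextic form in the $\hat\theta_l$. After replacing each $\hat\theta_l$ by $\theta_l$, both sides become polynomials of degree ≤ 6e. We estimate the error in this replacement.

In types I and II, every $\hat\theta_l$ has order ≥ i. The bracket equals $\hat\theta_0^2Dh$, so it has order ≥ 3i, and the replacement changes it by $O(z^{n+i})$. Thus the two polynomials agree modulo $z^{n+4i}$. In the hyperelliptic case we also have $\theta_0\theta_{l+1}=\theta_1\theta_l$ exactly, since n > 2e.

In type III, the bracket and $\hat\theta_0$ have order ≥ i. The right side is $\hat\theta_0^2$ times a quartic form. Thus the two polynomials agree modulo $z^{n+i}$.

Under the stated inequalities, (3.1) therefore holds exactly for $\theta_0,\theta_1$. It gives a nonconstant map $\phi:\mathbb P^1\to C$ with
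$$\phi^*h=\theta_1/\theta_0,\qquad \phi^*\omega_l=\pm\theta_l\,dz/z\quad(l=0,1).$$
Hence g(C) = 0. Since deg φ ≤ e < p, every preimage of a pole of $\omega_l$ is a pole of $\phi^*\omega_l$.

In type II the pullbacks have poles only at ∞. Then $\omega_0$ and $\omega_1$ have the same polar divisor, of degree 2, so they are proportional. In type III the pullbacks have poles only at 0 and ∞, whereas the forms have at least three poles. Both conclusions are contradictions.

*The last assertion.* Here i = 1. After rescaling both forms and adding a multiple of $\omega_0$ to $\omega_1$, we have $\theta_0=z$ and $\theta_1=1$. The congruence above becomes
$$z^2\equiv z^6f(1/z)\pmod{z^6},$$
so $f(h)=h^4+c$. If c = 0, the relation is exact, which we have excluded. Otherwise C is the genus one curve $w^2=h^4+c$. It is supersingular in characteristic 7, since $(h^4+c)^3$ has no term in $h^6$. ∎

## 4. The Abel–Jacobi map near P

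By [DM, Theorem 2.4], X has semistable reduction. Let $\mathcal X$ be its stable model or its minimal regular model. All conjugates of P specialize to one point q, at which the completed local ring is
$$O[[x]]\qquad\text{or}\qquad O[[x,y]]/(xy-\pi^N).$$
In both cases K(P) = K(x(P)).

Contract all components of the special fibre that do not pass through q [BLR, §6.7]. This gives a normal projective model $\mathcal Y$, isomorphic to $\mathcal X$ near q. Its special fibre Y is reduced and connected.

Let $\mathcal F$ be the formal completion of $\operatorname{Pic}_{\mathcal Y/O}$ along the identity. We use the following standard facts; see [BLR, Chapter 8] and [Se, Chapter IV].

* $\mathcal F$ is a formal Lie group with Lie algebra $H^1(\mathcal Y,\mathcal O)$. Its points inject into $J(\bar K)$, since a line bundle trivial on both fibres is trivial.
* By duality, its invariant forms are the lattice $\Lambda=H^0(\mathcal Y,\omega_{\mathcal Y/O})$ in $H^0(X,\Omega^1)$. This lattice contains $H^0(\mathcal X,\omega_{\mathcal X/O})$.
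* $\Lambda/\pi=H^0(Y,\omega_Y)$ is the space of Rosenlicht's regular differentials on Y.

Every ω ∈ Λ has a unique expansion at q,
$$\omega=c\,\frac{dx}{x}+\alpha(x)\,dx+\beta(y)\,dy,$$
with c ∈ O and with α, β power series over O. If q is smooth, then c = β = 0.

**Lemma 4.1.** *There are morphisms $A_1,A_2:\operatorname{Spf}O[[t]]\to\mathcal F$ vanishing at 0, and a Galois-equivariant homomorphism $\iota:O_{\bar K}^\times\to J(\bar K)$ given on 1-units by a homomorphism $\widehat{\mathbb G}_m\to\mathcal F$, with the following properties.*

*The pullbacks of ω under $A_1$, $A_2$ and ι are α(t)dt, β(t)dt and c dt/t. Put $A(Q)=A_1(x(Q))+A_2(y(Q))$. If Q, Q′ specialize to q and v(x(Q)) = v(x(Q′)), then*
$$[Q-Q']=A(Q)-A(Q')+\iota\big(x(Q)/x(Q')\big). \tag{4.1}$$

*If q is smooth, the terms $A_2$ and ι are absent. If q is a separating node, then ι = 0. In that case $Y=Y_1\cup Y_2$ gives a decomposition $\mathcal F_k=\mathcal F_1\times\mathcal F_2$, and $\bar A_l$ maps into $\mathcal F_l$.*

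*Proof.* For smooth q, take the Abel–Jacobi map based at the section x = 0.

For a node we use the gluing description of line bundles, as in Contou-Carrère's local Abel–Jacobi map. Let S be an Artinian local O-algebra with residue field k. The punctured spectrum of the completed local ring of $\mathcal Y_S$ at q is
$$\operatorname{Spec}S((x))\sqcup\operatorname{Spec}S((y)).$$
A pair of units $(f_1,f_2)$ on it defines a line bundle $[f_1,f_2]$ on $\mathcal Y_S$ by formal gluing. We choose the sign so that a Cartier divisor supported at q, with local equation f, has class [f,f]. Define
$$A_1(t)=[1-t/x,\,1],\qquad A_2(t)=[1,\,1-t/y],\qquad \iota(t)=[1,\,t].$$

Let (a,b) and (a′,b′) be the coordinates of Q and Q′. Since a/a′ is a unit, the vertical parts of the divisors of x−a and x−a′ cancel. Hence (x−a)/(x−a′) is a local equation for Q−Q′. On the two branches it equals
$$\frac{1-a/x}{1-a'/x}\qquad\text{and}\qquad\frac a{a'}\cdot\frac{1-b/y}{1-b'/y}.$$
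This proves (4.1) modulo every power of π. Grothendieck's existence theorem then gives (4.1) itself.

Differentiating (4.1) in Q gives the pullback formulas, by uniqueness of the expansion of ω. If q is separating, the complement of q in Y has one connected component on each branch, and the last assertions follow from the construction. ∎

When q is a node, let ζ(σ) be the Teichmüller representative of the residue of x(σP)/x(P). This is a character of order prime to p, and it is unchanged when P is replaced by a conjugate. When q is smooth, put ζ = 1.

By (4.1) and (T), the prime-to-p part of [σQ−Q] is ι(ζ(σ)) for every conjugate Q of P. Its p-primary part lies in $\mathcal F$. Let M be the finite Galois module generated by these p-primary parts.

**Lemma 4.2.** *pM = 0.*

For e = 1 and good reduction this is due to Hoshi and Minamide. The group-theoretic step below follows Boxall, Ribet and Tamagawa; compare [BR] and [Rö].

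*Proof.* Suppose pM ≠ 0. Let Γ be the Galois group of the normal closure of K(P). By Proposition 2.4, some element of Γ acts trivially on M[p] but not on M. Such an automorphism of M has p-power order. So Γ contains an element σ of order p acting trivially on M[p].

Choose a conjugate Q moved by σ. Since ζ(σ) = 1, the class δ = [σQ−Q] is a nonzero element of M. It satisfies $\sum_{l<p}\sigma^l\delta=0$.

Suppose that some multiple δ′ of δ has order $p^2$. Then (σ−1)δ′ ∈ M[p], so
$$0=\sum_{l<p}\sigma^l\delta'=p\delta'+\binom p2(\sigma-1)\delta'=p\delta',$$
a contradiction. Thus pδ = 0 and σδ = δ.

This gives $\sigma^2Q+Q\sim2\sigma Q$. Hence σQ, and therefore Q, is a hyperelliptic branch point. Then 2δ = 0, which is impossible. ∎

Combining this with (2.1) and (4.1), we obtain:

**(4.2)** *If q is smooth or separating and P ∉ X(K), then [p]A(P) is K-rational, and some coordinate of P at q has valuation at most ε.*

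The purpose of the contraction is to supply enough forms on components of small genus.

**Lemma 4.3.** *Let $\mathcal X$ be the stable model, and let q be a smooth point or a nonseparating node. Choose a branch at q. Let C be the normalization of its component, and write q also for the corresponding point of C. Then the restriction of Λ/π to C contains a space V of*

* *type I, if g(C) ≥ 2;*
* *type II, if g(C) ≤ 1 and q is smooth;*
* *type III, if g(C) ≤ 1 and q is a node.*

*Proof.* All holomorphic forms on C occur, which settles type I.

Call a point of C *special* if it lies over a node of $\mathcal X_k$. Call two special points *equivalent* if their half-edges lie in the same connected component of the dual graph with the vertex C removed. Two distinct equivalent points lie on a cycle passing once through C. This cycle gives a form in Λ/π whose restriction to C has exactly these two simple poles.

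Suppose instead that a special point r is alone in its class. Then r is a separating node. The subcurve beyond r has positive arithmetic genus, and it is contracted to a unibranch point of Y. That point is singular: otherwise $\mathcal Y$ would be regular there, and the contracted subcurve would have arithmetic genus zero. By Rosenlicht's description, a form on C with polar divisor 2r, extended by zero, is regular on Y.

Thus every class supports a form whose polar divisor has degree 2. If q is a node, its class contains another point q′, and we take $\omega_1$ with poles q and q′.

If g(C) = 1, there is at least one special point. Taking $\omega_0$ holomorphic finishes this case.

If g(C) = 0, there are at least three special points, and forms with polar degree 2 have no zeros. For smooth q, two different classes, or three points of one class, give two independent such forms. For a node, choose a third special point q″. If q″ is equivalent to q′, take $\omega_0$ with poles q′ and q″. Otherwise take $\omega_0$ supported on the class of q″. ∎

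## 5. Proof of Theorem 1

Assume P ∉ X(K). We distinguish three cases according to the specialization q of P in the stable model.

### 5.1. Smooth points do not occur

Put τ = v(x(P)), so that τ ≤ ε by (4.2). Take $\tilde f$ as in (2.2) for x(P), and put
$$R=\mathfrak S[x]/(\tilde f),\qquad \mathfrak b=(u,x^p).$$
Then R is a lift of x(P), and $R/\mathfrak b$ is free over W. Map $R^\flat$ to a finite separable extension $\mathbb F$ of k((u)) by sending x to a root T of $\tilde f$ mod p. We have v(T) = τ.

Apply Lemmas 2.1 and 2.2 with $B=A_1$. For each ω ∈ Λ we get an element $\Psi_\omega$, with only weights ≤ e, such that
$$\Psi_\omega\equiv F_\omega(T)\pmod{(u,T^p)\,k[[u,T]]}. \tag{5.1}$$
Here $F_\omega$ is the reduction of the part of degree less than p of $\int\alpha(x)\,dx$.

Let γ ≥ −1/(p−1) be minimal such that $w_\gamma(T)\ge0$. This number is rational. We have $u\in O_\gamma$ and $j(u)\in(z^{p-1})$, so
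$$F_\omega(j(T))\equiv j(\Psi_\omega)\pmod{z^{p-1}}. \tag{5.2}$$
The right side is a polynomial of degree ≤ e.

By Lemma 4.3, we can choose ω with α(0) = 1. We claim that $j(\Psi_\omega)\ne0$.

* If γ > −1/(p−1), then j(u) = 0, and j(T) ≠ 0 by minimality. By (5.1), $j(\Psi_\omega)$ is a unit multiple of j(T).
* If γ = −1/(p−1), the claim follows from Lemma 2.3, since $v(\Psi_\omega)=\tau$.

By (5.2), j(T) therefore has order i with 1 ≤ i ≤ e.

Apply z d/dz to (5.2). It shows that a lift of j(T) to k[[z]] is a polynomial arc of precision n = p−1 for the space V of Lemma 4.3. This space has type I or II, and n+4i ≥ p+3 > 6e. This contradicts Proposition 3.1.

### 5.2. Separating nodes do not occur

By (4.2), one coordinate of P has valuation strictly between 0 and 1. So P also specializes to a separating node of the minimal regular model. We now apply §4 to that model, so that xy = π.

The two components $Y_1,Y_2$ of Y have positive arithmetic genus. Each therefore carries a regular differential that does not vanish at q.

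Take $\tilde f$, of degree m, as in (2.2) for x(P). Put d = m·v(x(P)), an integer with 0 < d < m. Make W[[x,y]] an $\mathfrak S$-algebra by u = xy. By (2.2),
$$\tilde f/x^d\in W[[x,y]],\qquad \tilde f/x^d\equiv x^{m-d}+c'y^d\pmod u,\qquad c'\in W^\times.$$

The ring $R=W[[x,y]]/(\tilde f/x^d)$ is Cohen–Macaulay of dimension two and finite over $\mathfrak S$. Hence it is free, and reduction modulo u shows that its rank is m. The image of R/E in K(P) also has rank m. So R is a lift of (x(P),y(P)).

The congruence above shows that $R/(u,x^p)$ and $R/(u,y^p)$ are free over W. Also $R^\flat[1/u]$ is étale over k((u)). Let $\mathbb F$ be one of its residue fields.

Apply Lemma 2.1 to $B=A_1(x)+A_2(y)$. Choose φ whose reduction is a function on $\mathcal F_1$ and whose associated form has α(0) a unit. Then $\bar F\in xk[[x]]^\times$, and $\bar G$ does not involve y. Lemma 2.2, with $\mathfrak b=(xy,x^p)$, gives an element
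$$\Psi_1\in x\,(R^\flat)^\times$$
with only weights ≤ e. By symmetry there is $\Psi_2\in y\,(R^\flat)^\times$ with only weights ≤ e.

These two elements generate the maximal ideal of $R^\flat$. Therefore
$$u=\Psi_1\Psi_2\,U(\Psi_1,\Psi_2)$$
for a power series U over k with constant term $U_0\ne0$.

Let S be the set of γ ≥ 0 for which both $w_\gamma(\Psi_1)$ and $w_\gamma(\Psi_2)$ are positive. It is nonempty and open in [0,∞). Since 2e < p, no truncation occurs in the product $\psi(\Psi_1)\psi(\Psi_2)$. By Gauss's lemma, every γ ∈ S satisfies
$$w_\gamma(u-U_0\Psi_1\Psi_2)>w_\gamma(\Psi_1\Psi_2)=w_\gamma(\Psi_1)+w_\gamma(\Psi_2). \tag{5.3}$$

The right side must then equal $w_\gamma(u)=1=v(\Psi_1)+v(\Psi_2)$. As $w_\gamma\le v$, we get $w_\gamma(\Psi_l)=v(\Psi_l)$ throughout S. Hence S is also closed, and 0 ∈ S.

Now (5.3) gives $w_0(u-U_0\Psi_1\Psi_2)>1$. But $\Psi_1\Psi_2$ has only weights ≤ 2e < p−1. The component of weight p−1 of $u-U_0\Psi_1\Psi_2$ is therefore u, which has valuation 1. This is a contradiction.

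If J has good reduction, every node is separating. **This proves part (b).**

### 5.3. Nonseparating nodes

Now assume the hypothesis of (a). Name the coordinates so that
$$\tau=v(x(P))\le v(y(P)).$$

A cycle through q gives a form in Λ with c = 1. Hence $\iota:\widehat{\mathbb G}_m\to\mathcal F$ is a closed immersion.

For each branch at q, Lemma 4.3 gives a form whose reduction is regular and nonzero at q on that branch. Combine these two forms and correct by a multiple of the form with c = 1. We obtain η ∈ Λ with c = 0 and with α(0), β(0) both units.

For any form with c = 0, put
$$I(Q)=\int_0^{x(Q)}\alpha(x)\,dx+\int_0^{y(Q)}\beta(y)\,dy.$$
The logarithm of $\mathcal F$ attached to this form kills torsion and kills $\iota(\widehat{\mathbb G}_m)$. By (4.1),
$$I(Q)=I(P)\quad\text{for every conjugate }Q\text{ of }P. \tag{5.4}$$
Until Step 5, I denotes the integral of η. Recall that $v(t^n/n)>v(t)$ whenever n ≥ 2 and v(t) > ε.

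**Step 1: the case τ > ε.** Expand I−I(P) as a Laurent series in x. On the circle v(x) = τ, each term of exponent n with |n| ≥ 2 is strictly smaller than the term of exponent 1 or −1. So the series has at most two zeros on this circle.

Thus [K(P):K] = 2. Let σ be the nontrivial automorphism. The p-primary part of [σP−P] has valuation at least 1/2 > ε, so it vanishes by (2.1). Hence [σP−P] = ι(±1), and 2P ∼ 2σP. This is the exception allowed in the theorem.

From now on assume τ ≤ ε, so that v(y(P)) ≥ 1−τ > τ. We derive a contradiction.

**Step 2: P is tamely ramified.** Suppose that a conjugate Q ≠ P has t = x(Q)/x(P) with ρ = v(t−1) > 0. The point δ = A(Q)−A(P) has valuation at least τ+ρ. Lemma 4.2 gives $\iota(t^p)=-[p]\delta$. By (2.1),
$$v(t^p-1)>\min\{e+\rho,\,p\rho\}.$$
The binomial expansion now forces e+ρ = pρ, that is, ρ = ε.

Thus x(Q)−x(P) has valuation τ+ε, and y(Q)−y(P) has larger valuation. Taylor expansion of the two integrals at P gives v(I(Q)−I(P)) = τ+ε. This contradicts (5.4).

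The kernel of ζ therefore fixes P. So K(P) = K(s), with $s^m=\pi$ and p ∤ m.

**Step 3: transfer to characteristic p.** After rescaling x and y by inverse constant units, write
$$x(P)=s^a(1+\xi),\qquad \tau=a/m,\qquad v(\xi)>0.$$
Define
$$B(t_1,t_2,t_3)=A_1(t_1)+A_2(t_2)+\iota(1+t_3).$$
The Galois displacements of B(x(P),y(P),ξ) are the p-primary parts of the classes [σP−P]. By Lemma 4.2, Lemma 2.1 applies to this point.

Let Ξ ∈ sW[[s]] be the Teichmüller expansion of ξ. Let R be the monomial lift whose monoid is generated by a, m−a and the exponents of Ξ, with
$$T_1=s^a(1+\Xi),\qquad T_2=u^N/T_1,\qquad T_3=\Xi.$$
We view $R^\flat$ inside $\mathbb F=k((s))$, and keep the same letters for reductions modulo p. Let $\mathfrak n$ be the ideal generated by all nonconstant monomials. Let ℓ(t) be the part of degree less than p of log(1+t), and define $F_\omega$ as in §5.1.

Use Lemma 2.2 with $\mathfrak b=(s^{m-a})+\mathfrak n^p$. For every ω ∈ Λ it gives an element $\Psi_\omega$, with only weights ≤ e, such that
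$$\Psi_\omega\equiv\bar c\,\ell(\Xi)+F_\omega(T_1)\pmod{(s^{m-a})+\mathfrak n^p}. \tag{5.5}$$

For η we can say more. Since $\iota^*\eta=0$, we may choose φ on the quotient $\mathcal F/\iota(\widehat{\mathbb G}_m)$. Then H does not involve $t_3$. Apply Lemma 2.2 to $(T_1,T_2)$ with $\mathfrak b=(s^{m-a},s^{2a})$. After scaling, we obtain
$$\Psi'=\sum_{l=0}^eu^{-l}b_l^p\equiv T_1\pmod{(s^{m-a},s^{2a})},\qquad b_l\in k[[T_1,T_2]]. \tag{5.6}$$
By Lemma 2.3, the weight i of $s^a$ satisfies
$$(p-1)\tau\le i\le e.$$

**Step 4: construction of an arc.** Consider $s^a$ and the monomials of Ξ of nonzero weight. Let κ be the least ratio of valuation to weight among them, and put γ = −κ. Then
$$0<\kappa\le\tau/i\le1/(p-1).$$

For l = 1, 2, the monomial $s^{m-la}$ has weight p−1−li > 0. Its valuation satisfies
$$1-l\tau\ge\frac{p-1-li}{p-1}.$$
It follows that $R^\flat$ and $s^{m-2a}$ lie in $O_\gamma$, and that
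$$j(\mathfrak n^p)=0,\qquad j(s^{m-a})\in(z^{p-1-i}).$$
If κ < 1/(p−1), then moreover $j(s^{m-a})=j(s^{m-2a})=0$.

We claim that κ = τ/i. Suppose not. Then κ < 1/(p−1) and $j(s^a)=0$. Also j(Ξ) ≠ 0, because distinct monomials attaining the minimum have distinct weights.

By (5.5) for a form with c = 1, the element λ = ℓ(j(Ξ)) is a polynomial of degree ≤ e. By (5.6),
$$j(\Psi'/s^a)=1+j(\Xi).$$
The weights of $\Psi'/s^a$ lie in {−i,…,e−i} modulo p. So 1+j(Ξ) is congruent modulo $z^{p-i}$ to a nonzero polynomial S(z) of degree ≤ e−i.

With D = z d/dz, we obtain
$$DS\equiv S\cdot D\lambda\pmod{z^{p-i}}.$$
Both sides have degree at most 2e−i < p−i, so they are equal. Since Dλ has no constant term, comparing degrees gives Dλ = 0. Hence λ = 0 and j(Ξ) = 0. This contradiction proves the claim.

Therefore $j(s^a)=c_1z^i$ with $c_1\ne0$. Represent j(Ξ) by a polynomial. On the curve C corresponding to the x-branch, consider the arc
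$$x=c_1z^i\big(1+j(\Xi)\big).$$
By (5.5), the restriction $\bar c\,dx/x+\bar\alpha(x)\,dx$ of ω to C pulls back to
$$\big(i\bar c+Dj(\Psi_\omega)+O(z^n)\big)\frac{dz}{z}.$$
Here we may always take n = p−1−i, and we may take n = p if τ < i/(p−1). This is a polynomial arc for the space V of Lemma 4.3, which has type I or III.

**Step 5: conclusion.** We have n+i ≥ p−1 ≥ 6e, so n > 3e and n+4i > 6e. Proposition 3.1 excludes type I. It also excludes type III, unless p = 6e+1 and τ = i/(p−1).

The only remaining case is p = 7, e = i = 1 and τ = 1/6. By Proposition 3.1, C is then a supersingular elliptic curve.

Choose a form in Λ with c = 0 that restricts to a nonzero holomorphic form on C, and write $\alpha=\sum\alpha_nx^n$. Then $\alpha_0$ is a unit. The Cartier operator kills this holomorphic form, so π | $\alpha_6$.

In the corresponding integral I(P), the term $\alpha_0x(P)$ has valuation 1/6. Every other term $\alpha_{n-1}x(P)^n/n$ has larger valuation, and the integral in y has valuation at least 5/6. Hence v(I(P)) = 1/6. But (5.4) shows that I(P) ∈ K. This contradiction completes the proof of Theorem 1. ∎

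## 6. Proof of Theorem 2

Let p ≡ 1 (mod 4) and $k=\bar{\mathbb F}_p$. Let K be the subfield of index 4 in $W[1/p](\mu_p)$. Then e = (p−1)/4 and ε = 1/4.

Choose an elliptic curve with good ordinary reduction,
$$E_1:\ y^2=U(U-a)(U-b),\qquad a,\,b,\,a-b\in O^\times.$$
Its formal group is isomorphic to $\widehat{\mathbb G}_m$. It therefore has a point Q of order p with v(U(Q)) = −1/2 and with Galois orbit {±Q, ±iQ}, where $i^2\equiv-1$ (mod p).

We may assume that
$$U(Q)+U(iQ)\ne a+b. \tag{6.1}$$
Indeed, in a fixed coordinate the three sums of two roots of the cubic are distinct. So (6.1) fails for at most one choice of the root placed at 0.

Let T = (0,0), and put
$$U_1=U(T+Q)=\frac{ab}{U(Q)},\qquad U_2=U(T+iQ)=\frac{ab}{U(iQ)}.$$
These two elements form a Galois orbit and have valuation 1/2. Their sum S and product N lie in πO.

The equation
$$(S-a-b)\,UU'+(ab-N)(U+U')+(a+b)N-abS=0$$
defines a Möbius involution U′ = κ(U) over K. It exchanges a with b, and $U_1$ with $U_2$. Put
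$$c=\kappa(0)=\frac{abS-(a+b)N}{ab-N}\in\pi O.$$
By (6.1), c ≠ 0. Define the genus two curve
$$X:\ y^2=(h^2+c)(h^2+c-a)(h^2+c-b).$$
Its reduction is irreducible with one node, so X is semistable.

The substitutions $U=h^2+c$ and w = hy give maps from X to $E_1$ and to the genus one curve
$$E_2:\ w^2=(U-c)\,U(U-a)(U-b).$$
The invariant forms pull back to multiples of h dh/y and dh/y. So $J\to E_1\times\operatorname{Jac}(E_2)$ is an isogeny.

Let P ∈ X lie over T+Q. Then $h(P)^2=U_1-c$, so v(h(P)) = 1/4 and P is ramified. It is not a branch point, since y(P) ≠ 0. All its conjugates map to torsion points of $E_1$. It remains to consider their images in $E_2$.

The involution κ permutes the branch points 0, c, a, b of $E_2$ by a double transposition. It is therefore induced by translation by a point of order 2. Since translations preserve dU/w, this translation is
$$(U,w)\longmapsto\Big(\kappa(U),\,\frac{d\kappa}{dU}\,w\Big).$$

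Above $U_1$ and $U_2$ we have $(w/U)^2\equiv ab$ modulo the maximal ideal. The two points above either value are thus distinguished by the residue of w/U. Galois conjugation preserves this residue, because k is algebraically closed. The translation preserves it too, because $(d\kappa/dU)(U_1)\equiv-1$ and $U_2/U_1\equiv-1$.

Hence the image in $E_2$ of any conjugate of P is either the image of P or its translate by this point of order 2. So every class [σP−P] has torsion image under the isogeny, and P satisfies (T). ∎
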